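# Long-range scattering in crystals: completeness at Coulomb decay and failure just beyond it

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study long-range perturbations of periodic Schrödinger operators on $\mathbb R^d$ and on periodic graphs, with no assumption on band crossings. We prove that the modified wave operators are complete for Coulomb-type potentials in every dimension, and for all symbols of negative order in dimensions $d\le2$. In every dimension $d\ge3$ we show that completeness can fail for real-analytic symbols of size $|x|^{-1}(\log|x|)^\beta$, with $\beta>0$ arbitrarily small.

## 1. Introduction

### 1.1 Previous results

Nakamura [N] constructed modified wave operators on $\mathbb Z^d$. Adapting Hörmander [Hö], he treated the lattice potential as a smooth symbol and solved a Hamilton–Jacobi equation on the torus of quasi-momenta. We use this idea to study asymptotic completeness in a general crystal. The best previous results known to us are these.

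* Gérard and Nier developed Mourre theory for periodic Schrödinger operators [GN1] and proved completeness for short-range perturbations [GN2]. For long-range perturbations, [GN2] constructs asymptotic observables and modified wave operators, but does not establish completeness.
* Tadano proved long-range completeness on $\mathbb Z^d$ [T1], on the hexagonal lattice [T2], and on general lattices [T3]. The last result covers only energies at which the Bloch variety is a smooth graph near every point of the Fermi surface. Band crossings can violate this condition on whole intervals of energy.

The remaining question is whether a long-range force can drive the quasi-momentum into a band crossing with positive probability. We show that a Coulomb force cannot, and that a logarithmically stronger force can.

### 1.2 Setting

Let $\Gamma\subset\mathbb R^d$ be a lattice, $\mathbb T=\mathbb R^d/\Gamma^*$, and $\mathfrak h$ a separable Hilbert space. We identify $\mathcal H=\ell^2(\Gamma;\mathfrak h)$ with $L^2(\mathbb T;\mathfrak h)$, so that the cell index is $n=i\nabla_k$. Let
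$$H_0=\int_{\mathbb T}^\oplus h(k)\,dk$$
be self-adjoint and bounded below, with $(h(k)+i)^{-1}$ compact and real-analytic in $k$. This includes $-\Delta+V_{\rm per}$ on $\mathbb R^d$ for every bounded real periodic $V_{\rm per}$, with $\mathfrak h=L^2(\text{cell})$. It also includes all finite-range periodic operators on graphs with finitely many vertices per cell.

Write $V\in S^{-\mu}$ if $V$ is real and smooth on $\mathbb R^d$ and $|\partial^\alpha V(x)|\le C_\alpha\langle x\rangle^{-\mu-|\alpha|}$ for all $\alpha$. Potentials on $\Gamma$ with the corresponding difference estimates have such an extension [N, Lemma 2.1]. We assume $\mu>0$, and without loss of generality $\mu<1$. Put
$$H_L=H_0+V(n),\qquad H=H_L+V_S,$$
where $V_S$ is symmetric on $D(H_0)$ and $\langle n\rangle^{1+\delta}V_S(H_0+i)^{-1}$ is compact for some $\delta\in(0,1)$. The difference between $V$ evaluated at the actual position and $V(n)$ can be included in $V_S$.

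We say that $V$ is of **Coulomb type** if there is $C$ such that
$$\limsup_{|x|\to\infty}|x|^{1+|\alpha|}|\partial^\alpha V(x)|\le C^{1+|\alpha|}\,|\alpha|!\qquad\text{for all }\alpha.\tag{1.1}$$
For example, $-\Delta+V_{\rm per}+\sum_jZ_j|x-x_j|^{-1}$ on $\mathbb R^3$, with finitely many charges, fits this setting with the Coulomb-type potential $V=(\sum Z_j)\langle x\rangle^{-1}$.

A **chart** $(B,\lambda,P)$ consists of an open ball $B\subset\mathbb T$, a real function $\lambda$ and nonzero orthogonal projections $P(k)$. We require that $\lambda$ and $P$ are smooth near $\overline B$, and that $hP=\lambda P$ and $\nabla\lambda\ne0$ there. The chart is **full** if $P(k)$ is the whole eigenprojection for $\lambda(k)$.

A **phase** for a chart is a smooth real function $S(t,k)$, defined for large $t$ and $k$ near $\overline B$, such that
$$\partial_tS=\lambda+V(\nabla S),\qquad \nabla S=t\nabla\lambda+O(t^{1-\mu}),\qquad\nabla^2S=O(t).$$

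We show below that phases exist. We also show that there are countably many full charts, and Borel sets $B_j'\Subset B_j$, such that the projections $\Pi_j=1_{B_j'}P_j$ are mutually orthogonal and sum to $P_{ac}(H_0)$. Choose phases $S_j$ and define
$$W=\operatorname*{s-lim}_{t\to+\infty}\ e^{itH}\sum_je^{-iS_j(t,k)}\Pi_j .$$

If $\mu>1/2$, the difference between $S_j$ and Dollard's phase $t\lambda_j+\int_0^tV(s\nabla\lambda_j)\,ds$ has time derivative $O(t^{-2\mu})$, so it converges. For Coulomb-type potentials one may therefore use Dollard's modifier without changing the range.

We treat $t\to+\infty$. The results for $t\to-\infty$ follow by complex conjugation, which preserves our hypotheses.

### 1.3 Results

**Theorem 1.** *The operator $W$ exists, is isometric on $\mathcal H_{ac}(H_0)$, and intertwines $H_0$ and $H$. Moreover,*
$$\operatorname{Ran}W=\mathcal H_{ac}(H)$$
*in each of the following cases:*

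*(a) $V$ is of Coulomb type and $d$ is arbitrary;*

*(b) $d\le2$ and $\mu>0$ is arbitrary.*

For the counterexample, let $H_\perp$ be a periodic Schrödinger or graph operator in the plane with a **Dirac point**. This means that $h_\perp(K)$ has a double eigenvalue $E_*$ which splits at $K+p$ as $E_*\pm c|p|+o(|p|)$, with $c>0$. The hexagonal lattice is an example. Smooth periodic potentials on $\mathbb R^2$ with this property are given by the main theorem of [FW].

For $d\ge3$ write $X=(x,z)$ with $x\in\mathbb R^2$, and let
$$H_0=H_\perp+\omega(D_z).$$
Here either $z\in\mathbb R^{d-2}$ and $\omega(\zeta)=|\zeta|^2$, or $z\in\mathbb Z^{d-2}$ and $\omega(\zeta)=2\sum\cos\zeta_j$. Let $J$ be rotation of $\mathbb R^2$ by $\pi/2$.

**Theorem 2.** *Let $\beta=2/N$, where $N\ge2$ is any integer. There is a real quadratic polynomial $f$ on $\mathbb R^2$ with the following property. Let*
$$V(X)=\frac{(\log r)^\beta}{r}\,f\Big(e^{-J\log r}\,\frac xr\Big),\qquad r=(4+|X|^2)^{1/2},\tag{1.2}$$
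*and $H=H_0+V(X)$. Then $\mathcal H_{ac}(H)$ contains an infinite-dimensional invariant subspace that is orthogonal to every limit*
$$\lim_{t\to+\infty}e^{itH}M(t)u,$$
*where $u\in\mathcal H$ and $M(t)$ is any uniformly bounded family commuting with the lattice translations. In particular, $W$ is not complete.*

By Cauchy's estimates, (1.2) satisfies
$$|\partial^\alpha V|\le C^{1+|\alpha|}|\alpha|!\,r^{-1-|\alpha|}(\log r)^\beta .$$
So Theorem 1(a) fails if (1.1) is relaxed by any positive power of the logarithm. Theorem 1(b) fails for every $d\ge3$ and every $\mu<1$.

The new results are (a), (b) and Theorem 2. We reprove existence and the spectral preliminaries in the form we need. For $d\ge3$ we do not decide the case of $V\in S^{-1}$ without (1.1), or the pure powers $\langle x\rangle^{-\mu}$ with $\mu<1$.

## 2. Band structure

Adding a constant to $H_0$, we assume $H_0,H_L,H\ge1$. We denote their inverses by $R_0,R_L,R$, and write $R_0(k)=h(k)^{-1}$.

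Let $E$ be an eigenvalue of $h(k)$, with eigenprojection $\Pi$. Call $(k,E)$ **critical** if there is no $a\in\mathbb R^d$ for which $-\Pi\,(a\cdot\nabla R_0(k))\,\Pi$ is positive definite on $\operatorname{Ran}\Pi$. Let $\mathcal T$ be the set of energies of critical points. Part (i) of the next lemma is a variant of the construction in [GN1].

**Lemma 3.**

*(i) The set $\mathcal T$ is closed and countable. For each $E\notin\mathcal T$ there are an open interval $I\ni E$, a constant $c>0$ and a real trigonometric polynomial vector field $F$ such that, for all $k$,*
$$-1_I(h)\,(F\cdot\nabla R_0)\,1_I(h)\ge c\,1_I(h).\tag{2.1}$$

*(ii) Let $g\in C_c^\infty(\mathbb R\setminus\mathcal T)$. Let $\Omega_g\subset\mathbb T$ be the open set of points near which $g(h)=\sum_ig(\lambda_i)P_i$, a finite sum over charts. Outside countably many analytic hypersurfaces, such a decomposition exists with full charts. If $d\le2$, then $\mathbb T\setminus\Omega_g$ is countable.*

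*Proof.* We use two elementary facts.

First, the zeros of a nonzero analytic function on a connected analytic manifold lie in countably many connected analytic hypersurfaces. Indeed, at each zero, some derivative in local coordinates vanishes and has nonzero gradient.

Second, let $\Delta$ be a bounded open interval whose endpoints are not in $\sigma(h(k_0))$. On a ball $B$ about $k_0$, Riesz projections represent the part of $h(k)$ with spectrum in $\Delta$ by an analytic Hermitian matrix $\mathsf m(k)$.

(i) Let $p(k,E)=\det(E-\mathsf m(k))$. We show, by induction on dimension, that the critical points on any connected analytic submanifold $\mathcal N\subset B\times\Delta$ have countably many energies. This is clear if $E$ is constant on $\mathcal N$.

Otherwise let $j$ be the least integer with $\partial_E^jp\not\equiv0$ on $\mathcal N$. Consider a point of $\mathcal N$ where $\partial_E^jp\ne0$ and $d(E|_{\mathcal N})\neq0$. If $j=0$, then $E$ is not an eigenvalue there. If $j\geq1$, choose a curve $(k(s),E(s))$ in $\mathcal N$ through this point, with $E'=1$. Along the curve the eigenvalue has constant multiplicity $j$, so its projection $\Pi$ is smooth. Differentiating $R_0\Pi=E^{-1}\Pi$ gives
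$$-\Pi\,(k'\cdot\nabla R_0)\,\Pi=E^{-2}\Pi,$$
so the point is not critical. All other points are zeros of the nonzero analytic function $|d(E|_{\mathcal N})|^2\,\partial_E^jp$, and the induction hypothesis applies to them. Hence $\mathcal T$ is countable.

Let $E\notin\mathcal T$. By continuity, (2.1) holds near each $k_0$ with a constant vector $F$ and a small interval $I$. A finite partition of unity gives a smooth field $F$ on $\mathbb T$, which we approximate uniformly by a trigonometric polynomial. Since (2.1) implies $I\cap\mathcal T=\emptyset$, the set $\mathcal T$ is closed.

(ii) Take $\Delta\supset\operatorname{supp}g$. A smooth eigenvalue branch with a smooth projection has nonzero gradient at every noncritical point. So it suffices to diagonalize $\mathsf m$ smoothly.

The number of distinct eigenvalues of $\mathsf m$ is the rank of the Hankel matrix $(\operatorname{tr}\mathsf m^{i+j})_{i,j}$. It is maximal off the zeros of a nonzero analytic minor. There the eigenvalues cannot split, so they and their full projections are analytic. This proves the first assertion, and the second when $d=1$.

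Let $d=2$, and write an exceptional curve locally as $\{s=0\}$ in analytic coordinates $(s,y)$. We claim that $\mathsf m$ is analytically diagonalizable near all but countably many points of this curve. We use Rellich's induction on the size of the matrix.

If $\mathsf m$ is scalar, there is nothing to prove. Otherwise its traceless part is $s^j\mathsf m_1$, with $\mathsf m_1(0,y)\not\equiv0$. Except at isolated $y$, the matrix $\mathsf m_1(0,y)$ has at least two distinct eigenvalues. Near such a point, the Riesz projections of $\mathsf m_1$ split $\mathsf m$ into smaller analytic blocks. Apply the induction hypothesis in countably many such neighbourhoods. ∎

For almost every $k$, each eigenvalue outside $\mathcal T$ therefore lies on the graph of a full chart. Choose a countable cover by relatively compact pieces of such graphs, and make the pieces disjoint. This gives the projections $\Pi_j$. Their sum dominates $1_{\mathbb R\setminus\mathcal T}(H_0)$, and hence $P_{ac}(H_0)$. It equals $P_{ac}(H_0)$ because $\nabla\lambda_j\ne0$.

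## 3. Velocity bounds and removal of the short-range part

Let $A=\frac12(F(k)\cdot n+n\cdot F(k))$, with $F$ as in Lemma 3. Then $i[R_0,A]=F\cdot\nabla R_0$, so (2.1) is a strict Mourre estimate for $H_0$ on $I$. We use two standard results.

**(M)** [ABG, Chapter 7]. Let $H'\ge1$, and suppose that $H'^{-1}-R_0$ is compact and of class $C^{1,1}(A)$. Then $H'$ has no singular continuous spectrum in $I$, and its eigenvalues in $I$ are locally finite. Near every other point of $I$, a strict Mourre estimate holds and $\langle A\rangle^{-s}$ is $H'$-smooth for $s>1/2$. Also, a bounded symmetric operator $T$ belongs to $C^{1,1}(A)$ if $\langle A\rangle^{1+\delta}T$ is bounded.

**(P)** [HSS, Theorem 1.1]. Suppose that $\theta(H')\in C^\infty(A)$ for all $\theta\in C_c^\infty(\mathbb R)$, and that a strict Mourre estimate holds on an open interval $I'$. Then there is $\vartheta>0$ such that, for $g\in C_c^\infty(I')$ and uniformly in $a\in\mathbb R$,
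$$\|1(A<a+\vartheta t)\,e^{-itH'}g(H')\,1(A\ge a)\|=O(t^{-2}).$$

The operator $A$ is a finite sum of lattice shifts times affine functions of $n$. Hence each iterated commutator of $A$ with $V(n)$ is a finite sum of shifts times symbols of order $-\mu$. It follows that $R_L=(1+R_0V)^{-1}R_0$ and all $\theta(H_L)$ belong to $C^\infty(A)$. They also belong to $C^\infty(n_i)$ for each coordinate $n_i$.

The differences $R_0-R_L$ and $R_L-R=R_LV_SR$ are compact, and $\langle n\rangle^{1+\delta}(R_L-R)$ is bounded. Since $\langle A\rangle^s\langle n\rangle^{-s}$ is bounded for $0\le s\le2$, (M) applies to $H_L$ and $H$. In particular, $\langle n\rangle^{-s}$ is locally smooth for both, outside a closed countable set, when $s>1/2$.

Take $s=(1+\delta)/2$. By interpolation,
$$H(RR_L)-(RR_L)H_L=R_L-R=\langle n\rangle^{-s}C\langle n\rangle^{-s}$$
with $C$ bounded. Kato's theory of locally smooth perturbations [Y1, §4.5] gives wave operators in both directions, with identifications $RR_L$ and $R_LR$. These identifications differ from $R_L^2$ and $R^2$ by compact operators. So the ordinary wave operators for $(H,H_L)$ exist and are complete.

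By the chain rule, **we may assume $H=H_L$ in Sections 3–6.** We write $\psi(t)=e^{-itH}\psi$.

**Lemma 4.** *There is a dense subspace $\mathcal G\subset\mathcal H_{ac}(H)$ such that each $\psi\in\mathcal G$ satisfies, for some $0<\kappa_0<\kappa_1$,*
$$\|1(|n|\le\kappa_0t)\psi(t)\|=O(t^{-2}),\qquad\|1(|n|\ge\kappa_1t)\psi(t)\|\to0 .$$

*Proof.* Let $\mathcal G$ be spanned by the vectors $\psi=g(H)u$, where $u$ is finitely supported and $g\in C_c^\infty$ is supported in an interval with a strict Mourre estimate.

Since $u\in D(A^2)$, (P) with $a=-\vartheta t/2$ gives $\|1(A<\vartheta t/2)\psi(t)\|=O(t^{-2})$. Since $A$ has finite range,
$$\|A^j1(|n|\le\kappa_0t)\|\le(C(\kappa_0t+j))^j.$$
Taking $j=\lfloor\kappa_0t\rfloor$ gives
$$\|1(|n|\le\kappa_0t)\,1(A\ge\vartheta t/2)\|\le(4C\kappa_0/\vartheta)^j,$$
which is exponentially small if $\kappa_0$ is small. This proves the first bound.

For the second, write $\psi(t)=e^{-it\theta(H)}\psi$ with a real $\theta\in C_c^\infty$, and let $b>\|[n_i,\theta(H)]\|$. The commutator Leibniz formula gives
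$$\|n_i^j\psi(t)\|\le\|n_i^j\psi\|+\int_0^t\Big(jb\,\|n_i^{j-1}\psi(s)\|+C_j\sum_{l\le j-2}\|n_i^l\psi(s)\|\Big)ds .$$
By induction, $\limsup t^{-j}\|n_i^j\psi(t)\|\le b^j\|\psi\|$. Hence $\limsup\|1(|n_i|\ge2bt)\psi(t)\|\le2^{-j}\|\psi\|$ for every $j$. ∎

## 4. Scattering in one chart

This section combines the Hamilton–Jacobi construction of [N] with the time-dependent method of [S] and [DG].

Fix a real $\chi\in C_c^\infty(\{|x|<1\})$ equal to $1$ near $0$. For $\kappa>0$ set
$$V_t(x)=(1-\chi(x/\kappa t))V(x).$$
For $G(x)=\int\hat G(\xi)e^{i\xi\cdot x}d\xi$, put $[G]_j=\int|\xi|^j|\hat G|\,d\xi$. Decomposing $V_t$ into dyadic pieces in $|x|$ and rescaling each piece gives
$$[\partial^\alpha V_t]_j=O(t^{-\mu-|\alpha|-j}).\tag{4.1}$$

For a smooth, possibly operator-valued function $g$, we have $e^{i\xi\cdot n}g(k)e^{-i\xi\cdot n}=g(k-\xi)$. Therefore
$$\|[G(n),g]\|\le[G]_1\|\nabla g\|_\infty,\qquad\|i[G(n),g]+\nabla g\cdot\nabla G(n)\|\le[G]_2\|\nabla^2g\|_\infty .\tag{4.2}$$
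For real $S(k)$ and $Y=n-\nabla S$, we also have
$$\|(G(n)-G(\nabla S))w\|\le[G]_1\|Yw\|+[G]_2\|\nabla^2S\|_\infty\|w\| .\tag{4.3}$$
To prove this, write
$$e^{i\xi\cdot n}-e^{i\xi\cdot\nabla S}=i\int_0^1e^{is\xi\cdot n}\,(\xi\cdot Y)\,e^{i(1-s)\xi\cdot\nabla S}ds,$$
move $\xi\cdot Y$ to the right, and integrate against $\hat G$.

**Lemma 5.** *Let $\lambda\in C^\infty(\mathbb T)$ be real. For large $T$ there is a smooth real $S$ on $[T,\infty)\times\mathbb T$ with*
$$\partial_tS=\lambda+V_t(\nabla S),\qquad\nabla S=t\nabla\lambda+O(t^{1-\mu}),\qquad\partial_k^\alpha S=O(t).$$
*If $U_\lambda(t)$ is the propagator of $\lambda(k)+V_t(n)$, then $e^{iS(t)}U_\lambda(t)$ converges strongly.*

*Proof.* Solve $\dot x=\nabla\lambda(k)$, $\dot k=-\nabla V_t(x)$, with $k(T)=\eta$ and $x(T)=T\nabla\lambda(\eta)$. The variational equations give
$$|\partial_\eta x(t)|\le Ct\sup_{T\le s\le t}|\partial_\eta k(s)|,\qquad|\partial_\eta k(t)-1|\le C\int_T^ts^{-2-\mu}|\partial_\eta x(s)|\,ds .$$
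Thus $\eta\mapsto k(t)$ is within $O(T^{-\mu})$ of the identity in $C^1$, and is a diffeomorphism of $\mathbb T$ for large $T$.

The same argument gives, inductively, $\partial^\alpha_\eta k=O(1)$ and $\partial_\eta^\alpha x=O(t)$, because the additional terms in $\partial_\eta^\alpha\dot k$ are $O(t^{-1-\mu})$. Also, $\frac d{dt}(x-t\nabla\lambda(k))=O(t^{-\mu})$. The method of characteristics now gives $S$, with $S(T)=T\lambda$ and $\nabla S(t,k(t))=x(t)$.

By the Hamilton–Jacobi equation, (4.1) and (4.2), the Heisenberg derivative of $Y_i=n_i-\partial_iS$ is
$$\nabla\partial_iS\cdot\big(\nabla V_t(n)-\nabla V_t(\nabla S)\big)+O(t^{-1-\mu}).$$
Let $w(t)=U_\lambda(t)w$ with $w\in D(\langle n\rangle)$. Applying (4.3) to $\nabla V_t$ gives
$$\|Yw(t)\|\le C+C\int_T^ts^{-1-\mu}(\|Yw(s)\|+1)\,ds .$$
By Gronwall's inequality, $\|Yw(t)\|$ is bounded. By (4.3) again,
$$\Big\|\frac d{dt}e^{iS}w(t)\Big\|=\|(V_t(n)-V_t(\nabla S))w(t)\|=O(t^{-1-\mu}).\qquad∎$$

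Given a chart, extend $\lambda$ smoothly to $\mathbb T$. For any $\kappa<\min_{\overline B}|\nabla\lambda|$, Lemma 5 provides a phase.

*The difference $\Delta$ of two phases converges uniformly on $B$.* Indeed, subtracting the two equations gives $\partial_t\Delta=b\cdot\nabla\Delta$ near $\overline B$, where $b$ and $\nabla b$ are $O(t^{-1-\mu})$. So $\Delta$ is constant along the curves $\dot k=-b$. Traced back from $B$ to a fixed large time, these curves stay near $\overline B$ and have bounded derivatives with respect to their endpoints. Hence $\nabla\Delta$ is bounded on $B$, and $\partial_t\Delta$ is integrable.

**Lemma 6.** *Let $S$ be a phase for a chart $(B,\lambda,P)$, and let $Q=\rho P$ with $\rho\in C_c^\infty(B)$. Then $e^{itH}e^{-iS}Q$ and $e^{iS}Qe^{-itH}P_{ac}(H)$ converge strongly.*

*Proof.* By the preceding paragraph, we may use the phase of Lemma 5 with $\kappa$ as small as we wish.

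Let $w(t)=e^{-iS}Qu$ with $u$ finitely supported. Then $Yw=e^{-iS}nQu$ is bounded, and
$$(H-i\partial_t)w=(V-V_t)(n)\,w+(V_t(n)-V_t(\nabla S))\,w .$$
The first term is $O(t^{-\infty})$ by nonstationary phase, since $\kappa<\min_{\overline B}|\nabla\lambda|$. The second is $O(t^{-1-\mu})$ by (4.3). Cook's method gives the first limit.

For $\psi\in\mathcal G$, take $\kappa\le\kappa_0$. Lemma 4 and (4.2) give
$$(i\partial_t-\lambda-V_t)\,Q\psi(t)=[Q,V_t]\psi(t)+Q(V-V_t)\psi(t)=O(t^{-1-\mu}).$$
So $U_\lambda(t)^*Q\psi(t)$ converges. Lemma 5 and density give the second limit. ∎

Each $\operatorname{Ran}\Pi_j$ lies in the range of such a $Q$. Hence $W$ exists and is isometric on $\mathcal H_{ac}(H_0)$. Since $S_j(t+s)-S_j(t)\to s\lambda_j$, it intertwines $H_0$ and $H$. In particular, $\operatorname{Ran}W\subset\mathcal H_{ac}(H)$.

## 5. A Coulomb force cannot concentrate the quasi-momentum

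We use the asymptotic quasi-momentum, as in [GN2]. Let $U(t)$ be the propagator of $H_0+V_t(n)$, with $U(1)=1$. For scalar $g\in C^\infty(\mathbb T)$, (4.2) shows that
$$g^+=\lim_{t\to\infty}U(t)^*g(k)U(t)$$
exists in norm. The map $g\mapsto g^+$ extends to a representation of $C(\mathbb T)$. Let $P^+$ be its spectral measure.

For $\psi\in\mathcal G$ and $\kappa=\kappa_0/2$, Lemma 4 and Cook's method give $\psi(t)=U(t)u_\psi+o(1)$ for some $u_\psi$. By density, every $\psi\in\mathcal H_{ac}(H)$ therefore determines a measure $\nu_\psi$ on $\mathbb T$, of mass $\|\psi\|^2$, by
$$\int g\,d\nu_\psi=\lim_{t\to\infty}\langle\psi(t),g(k)\psi(t)\rangle .$$
For $\psi\in\mathcal G$ we have $\nu_\psi=\langle u_\psi,P^+(\cdot)u_\psi\rangle$. The map $\psi\mapsto\nu_\psi$ is continuous in total variation.

**Proposition 7.** *If $V$ is of Coulomb type, then $\nu_\psi(\Sigma)=0$ for every $\psi\in\mathcal H_{ac}(H)$ and every smooth hypersurface $\Sigma\subset\mathbb T$.*

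The idea is that a state converging to $\Sigma$ must be exponentially localized within distance $O(1/t)$ of $\Sigma$. It is also confined to $|n|\le Ct$. The uncertainty principle makes these two properties incompatible.

*Proof.* We may assume $\psi\in\mathcal G$. We may also replace $\Sigma$ by a small compact piece $\Sigma_0$. Choose real $\varphi,\rho\in C^\infty(\mathbb T)$ with $\varphi=0$ and $\rho=1$ on $\Sigma_0$, and with $|\nabla\varphi|\ge1$ on $\operatorname{supp}\rho$.

Let $\mathcal M$ be the closed subspace of vectors $u$ such that $\zeta(n/t)U(t)u\to0$ for every smooth $\zeta$ that is constant near infinity and vanishes near $\{2\kappa\le|y|\le\kappa_1\}$. By Lemma 4, $u_\psi\in\mathcal M$. Since $[\zeta(n/t),g(k)]=O(1/t)$, the space $\mathcal M$ is invariant under every $g^+$, and hence under $P^+(\Sigma_0)$.

Put $u=P^+(\Sigma_0)u_\psi\in\mathcal M$ and $u(t)=U(t)u$. Then
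$$\varphi\, u(t)\to0,\qquad(1-\rho)u(t)\to0 .\tag{5.1}$$
We must show that $u=0$.

**Step 1: commutators.** Write $\operatorname{ad}G=[\varphi(k),G]$. Then
$$\varphi^jG=\sum_{l=0}^j\binom jl(\operatorname{ad}^lG)\,\varphi^{j-l}.\tag{5.2}$$
Expand $\varphi(k)=\sum_{m\in\Gamma}c_mT_m$ in the shifts $(T_mu)(n)=u(n-m)$, and let $\delta_mG=G-G(\cdot+m)$. For a multiplication operator $G(n)$,
$$\operatorname{ad}^lG=\sum_{m_1,\dots,m_l}c_{m_1}\cdots c_{m_l}\,T_{m_1+\dots+m_l}\,(\delta_{m_1}\cdots\delta_{m_l}G)(n).\tag{5.3}$$
The iterated difference is bounded by $\prod|m_i|_1$ times the supremum of the derivatives of $G$ of order $l$ within distance $\sum|m_i|$ of $n$. Also, $\sum|m|_1|c_m|<\infty$. Since $V\in S^{-1}$, we obtain
$$\|\operatorname{ad}^lV_t\|\le C_l\,t^{-1-l}.\tag{5.4}$$

Fix $m_1,\dots,m_l$ and let $|n|\ge3\kappa t/2$. For large $t$, the iterated difference involves only points with $|x|\ge\kappa t$, where $V_t=V$. Hence (1.1) and dominated convergence in (5.3) give constants $C_0\ge1$ and $\Lambda$, *independent of $l$*, with
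$$\limsup_{t\to\infty}\,t^{1+l}\,\|(\operatorname{ad}^lV_t)\,1(|n|\ge3\kappa t/2)\|\le C_0\Lambda^l\,l!\,.\tag{5.5}$$

**Step 2: all moments are bounded.** The multiplier $\varphi$ commutes with $H_0$. Integrate the derivative of $U(t)^*\varphi^ju(t)$ from infinity, using (5.1) and (5.2). For $j\ge1$ this gives
$$\|\varphi^ju(t)\|\le\sum_{l=1}^j\binom jl\int_t^\infty\|(\operatorname{ad}^lV_s)\,\varphi^{j-l}u(s)\|\,ds .\tag{5.6}$$
By (5.4) and induction,
$$a_j:=\frac1{j!}\limsup_{t\to\infty}\|(t\varphi)^ju(t)\|<\infty .$$

**Step 3: the cutoff region does not contribute.** Take $\zeta\in C_c^\infty(\{|y|<2\kappa\})$ with $\zeta\ge0$ and $\zeta=1$ on $\{|y|\le3\kappa/2\}$. Put $\zeta_t=\zeta(n/t)$.

By (5.3), dominated convergence and $u\in\mathcal M$, we have $t^l(\operatorname{ad}^l\zeta_t)u(t)\to0$ for each $l\ge0$. Also, $(\operatorname{ad}^l\zeta_t)^*=(-1)^l\operatorname{ad}^l\zeta_t$. By (5.2) and Step 2,
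$$\langle(t\varphi)^ju(t),\zeta_t(t\varphi)^ju(t)\rangle=\sum_{l=0}^j(-1)^l\binom jl\big\langle t^l(\operatorname{ad}^l\zeta_t)u(t),(t\varphi)^{2j-l}u(t)\big\rangle\to0 .$$
Thus, for each $j$,
$$\|1(|n|<3\kappa t/2)\,(t\varphi)^ju(t)\|\to0 .\tag{5.7}$$

**Step 4: factorial bounds.** By (5.4), (5.5) and (5.7), the integrand in (5.6) is at most
$$\big(C_0\Lambda^l\,l!\,(j-l)!\,a_{j-l}+o(1)\big)\,s^{-1-j}.$$
Consequently
$$a_j\le\frac{C_0}j\sum_{l=1}^j\Lambda^la_{j-l},$$
and by induction $a_j\le(C_0\Lambda)^j\|u\|$.

Let $\pi_t$ be the spectral measure of $t\varphi(k)$ in the state $u(t)$. These measures are tight. Along a sequence $t\to\infty$ they converge weakly to a measure $\pi$ of mass $\|u\|^2$, and
$$\int x^{2j}\,d\pi\le(j!)^2(C_0\Lambda)^{2j}\|u\|^2 .$$
So $\pi$ has an exponential moment. Its Fourier transform $\hat\pi(s)=\int e^{isx}d\pi$ is therefore real-analytic on $\mathbb R$.

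**Step 5: $\hat\pi$ has compact support.** Let $1_t=1(|n|\le(\kappa_1+1)t)$. By (5.1) and $u\in\mathcal M$,
$$\hat\pi_t(s)=\langle u(t),1_t\,\rho e^{ist\varphi}\,1_t\,u(t)\rangle+o(1).$$
The matrix entries of $\rho e^{ist\varphi}$ are a fixed constant times
$$\int_{\mathbb T}e^{i((n-n')\cdot k+st\varphi(k))}\rho(k)\,dk .$$
Fix $|s|>2\kappa_1+3$, and let $|n|,|n'|\le(\kappa_1+1)t$. The gradient of the phase has length at least $t$ on $\operatorname{supp}\rho$, so these entries are uniformly $O(t^{-\infty})$. There are $O(t^{2d})$ of them. Hence $\hat\pi(s)=0$ for $|s|>2\kappa_1+3$.

By analyticity, $\hat\pi\equiv0$. In particular $\|u\|^2=\hat\pi(0)=0$. ∎

## 6. Proof of Theorem 1

Let $\psi\in\mathcal H_{ac}(H)$ be orthogonal to $\operatorname{Ran}W$. By Lemma 6, $e^{iS_j}\Pi_j\psi(t)$ converges in norm. Its weak limit is $\Pi_jW^*\psi=0$. Hence $\Pi_j\psi(t)\to0$ for every $j$.

Now take any chart, not necessarily full, and let $Q$ be as in Lemma 6. The vector $w=\lim e^{iS}Q\psi(t)$ lies in $\mathcal H_{ac}(H_0)$. Each $\Pi_j(k)$ is a spectral projection of $h(k)$, so it commutes with $Q(k)$. Thus $\Pi_jw=0$ for all $j$. Therefore $w=0$, that is, $Q\psi(t)\to0$.

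Let $g\in C_c^\infty(\mathbb R\setminus\mathcal T)$ and $\psi'=g(H)\psi$. For $\rho\in C_c^\infty(\Omega_g)$, the operator $\rho\,g(H_0)$ is a finite sum of such operators $Q$. Since $g(H)-g(H_0)$ is compact, we obtain $\rho\,\psi'(t)\to0$. Hence
$$\nu_{\psi'}(\Omega_g)=0 .$$

In case (a), Lemma 3 and Proposition 7 give $\nu_{\psi'}(\mathbb T\setminus\Omega_g)=0$.

In case (b), the set $\mathbb T\setminus\Omega_g$ is countable, so it suffices to show that the measures $\nu$ have no atoms. Fix $k_0$ and $\theta\in C_c^\infty(\mathbb R\setminus\sigma(h(k_0)))$. If $\rho$ is supported close enough to $k_0$, then $\rho\,\theta(H_0)=0$, so $\rho\,\theta(H)$ is compact. Thus $\nu_{\theta(H)u}(\{k_0\})=0$ for all $u\in\mathcal H_{ac}(H)$. These vectors $\theta(H)u$ are dense in $\mathcal H_{ac}(H)$, because $\sigma(h(k_0))$ is discrete. So no $\nu$ has an atom at $k_0$.

In both cases $g(H)\psi=0$ for every $g\in C_c^\infty(\mathbb R\setminus\mathcal T)$. Since $\mathcal T$ is closed and countable, $\psi=0$. ∎

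## 7. Proof of Theorem 2

The particle will move freely in $z$, with velocity $v$, while its transverse quasi-momentum spirals into $K$. Yafaev [Y2, Y3] produced extra scattering channels in other settings by localizing a state in a moving well. Here we use a rotating saddle together with the conical singularity.

Dividing $H$ by $c$ only multiplies $\omega$ and $f$ by constants, so we assume $c=1$. Fix $\zeta_0$ with $v_0=\nabla\omega(\zeta_0)\ne0$. All estimates below are uniform for $v$ near $v_0$. We write $D=-i\nabla$ and denote the Pauli matrices by $\sigma_1,\sigma_2,\sigma_3$, with $\sigma=(\sigma_1,\sigma_2)$.

### 7.1 An elliptic equilibrium

Put $L=1+J$ and $\varrho=(|v|^2+|y|^2)^{1/2}$. For $y,q\in\mathbb R^2$ define
$$f_v(y)=\varrho^{-1}f(\varrho^{-1}e^{-J\log\varrho}y),\qquad\mathfrak a_v(y,q)=|q|-q\cdot Ly+f_v(y).$$
In polar coordinates one sees that $y\mapsto\varrho^{-1}e^{-J\log\varrho}y$ is a local diffeomorphism at $y_0=(\frac12,-\frac12)$. We can therefore choose the quadratic polynomial $f$ so that
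$$\nabla f_{v_0}(y_0)=(1,-1),\qquad\nabla^2f_{v_0}(y_0)=\operatorname{diag}(-1,3).$$

With $q_0=(1,0)$, the point $(y_0,q_0)$ satisfies the equilibrium equations
$$Ly=q/|q|,\qquad\nabla f_v(y)=L^Tq\tag{7.1}$$
at $v=v_0$. In the variables $(y_1,y_2,q_1,q_2)$, the linearized Hamiltonian flow has the matrix
$$\begin{pmatrix}-1&1&0&0\\-1&-1&0&1\\1&0&1&1\\0&-3&-1&1\end{pmatrix}.$$
Its characteristic polynomial is $(s^2+1)(s^2+2)$. By the implicit function theorem, (7.1) has a smooth solution $(y_v,q_v)$ for $v$ near $v_0$. The eigenvalues remain simple, and hence purely imaginary.

Write $q=q_v$. The subscripts $\parallel$ and $\perp$ denote components along $q/|q|$ and $Jq/|q|$. The Weyl quantization, in a variable $w\in\mathbb R^2$, of the quadratic part of $\mathfrak a_v$ at the equilibrium is
$$\mathcal Q_v=\frac{D_\perp^2}{2|q|}+T_0,\qquad T_0=-(Lw)\cdot D+i+\tfrac12\,w\cdot\nabla^2f_v(y_v)w .$$

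A linear symplectic change of variables, smooth in $v$, turns this quadratic form into two harmonic oscillators. Their signed frequencies $\gamma(v)=(\gamma_1,\gamma_2)$ satisfy $|\gamma_1(v_0)|=1$ and $|\gamma_2(v_0)|=\sqrt2$. Thus $\mathcal Q_v$ has an orthonormal basis of transformed Hermite functions $e_\alpha(v)$, $\alpha\in\mathbb N_0^2$, with eigenvalues $\eta_0+\alpha\cdot\gamma$. We need three properties.

* Each $e_\alpha$ is a Schwartz function depending smoothly on $v$.
* A polynomial of degree $l$ in $(w,D)$ maps $e_\alpha$ into the span of the $e_{\alpha'}$ with $|\alpha'|\le|\alpha|+l$.
* For any finite set of $\alpha\ne0$, we have $\alpha\cdot\gamma(v)\ne0$ near $v_0$, because $\sqrt2$ is irrational.

### 7.2 An approximate solution of the Dirac equation

Call a $\mathbb C^2$-valued family **tame** if it has the form $t^{-1}\tilde\Phi(t,v,x/t)$, where each Schwartz seminorm of each $v$-derivative of $\tilde\Phi$ is bounded by a power of $\log t$.

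**Lemma 8.** *There is a tame family $\Phi$, with $t\partial_t\Phi$ tame, such that $\|\Phi\|_{L^2}\to1$ and*
$$\|(\sigma\cdot D_x+V(x,tv)-i\partial_t)\Phi\|_{L^2}\le C\,t^{-1}(\log t)^{-1-1/N}.\tag{7.2}$$

*Proof.* **Rotating coordinates.** Put $\tau=\log t$ and $x=te^{\tau J}y$, and write $\Phi=t^{-1}e^{-i\tau\sigma_3/2}\phi(\tau,y)$. This unitary substitution turns $t(\sigma\cdot D_x+V-i\partial_t)$ into $\mathcal K-i\partial_\tau$, where
$$\mathcal K=\sigma\cdot D_y-(Ly)\cdot D_y+i-\tfrac12\sigma_3+tV(te^{\tau J}y,tv).$$
The operator $\mathcal K$ is symmetric.

Let $\varepsilon=\tau^{-1/N}$, so that $\tau^\beta=\varepsilon^{-2}$ and $\partial_\tau\varepsilon=-\varepsilon^{N+1}/N$. We need $(\mathcal K-i\partial_\tau)\phi=O(\varepsilon^{N+1})$.

The potential term is $O(\varepsilon^{-2})$ everywhere. For $|y-y_v|\le1$ it equals
$$\varepsilon^{-2}g(\varepsilon^N,y)+O(\varepsilon^\infty),\qquad g(s,y)=(1+s\log\varrho)^\beta f_v(y).$$

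**The ansatz.** Put $w=(y-y_v)/\varepsilon$ and
$$\phi=\varepsilon^{-1}\exp\Big(i\varepsilon^{-2}q\cdot(y-y_v)-i\int^\tau\big[\varepsilon^{-2}g(\varepsilon^N,y_v)+\eta(\varepsilon)\big]d\tau\Big)\,u(\varepsilon,w).\tag{7.3}$$
By (7.1), $\mathcal K-i\partial_\tau$ acts on $u$ as
$$\varepsilon^{-2}|q|(\sigma_\parallel-1)+\varepsilon^{-1}\big((\sigma_\parallel-1)D_\parallel+\sigma_\perp D_\perp\big)-\tfrac12\sigma_3+T-\eta .$$
Here $D=D_w$. For $|w|\le1/\varepsilon$, up to $O(\varepsilon^\infty)$,
$$\begin{aligned}T={}&-(Lw)\cdot D+i+\varepsilon^{-2}\big[g(\varepsilon^N,y_v+\varepsilon w)-g(\varepsilon^N,y_v)-\varepsilon\nabla f_v(y_v)\cdot w\big]\\&+\beta\varepsilon^{N-1}q\cdot w-\frac{i\varepsilon^N}N\big(1+w\cdot\nabla_w-\varepsilon\partial_\varepsilon\big).\end{aligned}$$
Since $N\ge2$, the Taylor expansion of $T$ in $\varepsilon$ is $T_0$ plus terms that raise the order in $\varepsilon$. All its coefficients are polynomial in $(w,D)$.

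Choose a basis of $\mathbb C^2$, smooth in $v$, in which
$$\sigma_\parallel=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad\sigma_\perp=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad\sigma_3=\begin{pmatrix}0&-i\\i&0\end{pmatrix}.$$
Write $u=(u^+,\varepsilon u^-)$. After multiplying the second component by $\varepsilon$, the equations become
$$(T-\eta)u^++D_\perp u^-+\tfrac i2\varepsilon u^-=0,\tag{7.4}$$
$$2|q|u^-=D_\perp u^++\varepsilon\big[(T-\eta)(\varepsilon u^-)-2D_\parallel u^--\tfrac i2u^+\big].\tag{7.5}$$

**Solving order by order.** Insert $u^\pm=\sum\varepsilon^ju_j^\pm$ and $\eta=\sum\varepsilon^j\eta_j$, with $0\le j\le N+1$. At order zero, take $u_0^+=e_0$ and $u_0^-=D_\perp e_0/(2|q|)$.

At order $j\ge1$, (7.5) expresses $u_j^-$ as $D_\perp u_j^+/(2|q|)$ plus known terms. Then (7.4) becomes
$$(\mathcal Q_v-\eta_0)u_j^+=\eta_je_0+F_j .$$
Here $F_j$ is a known finite combination of the $e_\alpha$. Its coefficients are smooth in $v$, and its indices are bounded independently of $v$. Set $\eta_j=-\langle e_0,F_j\rangle$, and solve for $u_j^+\perp e_0$ by dividing by $\alpha\cdot\gamma(v)$. Only finitely many divisors occur, so this is possible in a fixed neighbourhood of $v_0$.

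The errors in (7.4) and (7.5) are $O(\varepsilon^{N+2})$ in $L^2$. For $|w|\le1/\varepsilon$ this follows from Taylor's formula. The region $|w|>1/\varepsilon$ contributes $O(\varepsilon^\infty)$, because $u$ is Schwartz and the potential is $O(\varepsilon^{-2})$. The error in the original equation for $u$ is therefore $O(\varepsilon^{N+1})$.

**Making the phase real.** Now define $\phi$ by (7.3) with $\operatorname{Re}\eta$ in place of $\eta$. Then
$$(\mathcal K-i\partial_\tau)\phi=i(\operatorname{Im}\eta)\,\phi+O(\varepsilon^{N+1}).$$
The quantity $\|\phi\|^2=\|u\|^2$ is a polynomial in $\varepsilon$ with constant term $1$. Hence $\partial_\tau\|\phi\|^2=O(\varepsilon^{N+1})$. Pair the last equation with $\phi$ and take imaginary parts. Since $\mathcal K$ is symmetric, this gives $\operatorname{Im}\eta=O(\varepsilon^{N+1})$, which proves (7.2).

Finally, each derivative of (7.3) in $y$, $v$ or $\tau$ costs at most a power of $\tau$. This gives the tameness assertions. ∎

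### 7.3 Transfer to the crystal

From now on $n$ and $k$ denote the transverse cell index and quasi-momentum. Near $p=0$, choose analytic isometries $\iota(p):\mathbb C^2\to\mathfrak h_\perp$ onto the spectral subspace of the two crossing bands. Then
$$(h_\perp(K+p)-E_*)\,\iota(p)=\iota(p)\big(p_1A_1+p_2A_2+O(|p|^2)\big).$$
The Dirac point condition gives $(p_1A_1+p_2A_2)^2=|p|^2$. So $A_1$ and $A_2$ are anticommuting Hermitian involutions. After a change of basis, $A_j=\sigma_j$.

Let $\tilde\iota(k)$ be $\iota(k-K)$ times a smooth cutoff equal to $1$ near $K$. For a Schwartz function $\Phi$ define
$$\mathcal J\Phi=\tilde\iota(k)\Big[\,|\text{cell}|^{1/2}e^{iK\cdot n}\Phi(n)\Big].$$

By Poisson summation, the Fourier series of the bracket is the periodization of $\hat\Phi(k-K)$. For a tame family, $\hat\Phi$ is concentrated on $|p|\lesssim1/t$, with rapidly decreasing tails and constants bounded by powers of $\log t$. Hence, for every tame family,
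$$\|\mathcal J\Phi\|=\|\Phi\|_{L^2}+O(t^{-\infty}),\qquad\|1(|k-K|\ge\delta)\,\mathcal J\Phi\|=O(t^{-\infty})\quad(\delta>0),\tag{7.6}$$
$$\|(H_\perp-E_*)\mathcal J\Phi-\mathcal J\,\sigma\cdot D\Phi\|=O(t^{-2}\log^Ct).\tag{7.7}$$

Take $\Phi$ from Lemma 8. Let $\mathcal O$ be a small ball about $\zeta_0$, and let $a\in C_c^\infty(\mathcal O)$. After Fourier transformation in $z$, define
$$\Psi_a(t,\zeta)=e^{-it(E_*+\omega(\zeta))}\,a(\zeta)\,\mathcal J\Phi(t,\nabla\omega(\zeta),\cdot).$$
Then $\|\Psi_a(t)\|\to\|a\|$. Tameness gives $\|(z-t\nabla\omega)\Psi_a\|=O(\log^Ct)$.

We have $V\in S^{-3/4}$. Define $V_t$ as in Section 4, with $\kappa<\inf_{\mathcal O}|\nabla\omega|$. In the expression $V(X)\Psi_a$ we make four successive replacements, each with error $O(t^{-7/4}\log^Ct)$.

1. Replace $V(X)$ by $V_t(X)$. The difference is supported in $|z|\le\kappa t$, where $\Psi_a=O(t^{-\infty})$ by nonstationary phase in $\zeta$.
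2. Replace $V_t(X)$ by $V_t(n,z)$, using $\|\nabla V_t\|_\infty=O(t^{-7/4})$.
3. Replace $V_t(n,z)$ by $V_t(n,t\nabla\omega)=V(n,t\nabla\omega)$. This is (4.3) in the variable $z$, with $S=t\omega$. Its proof is the same for continuous and discrete $z$, and (4.1) gives bounds uniform in $n$.
4. Commute $V(n,t\nabla\omega)$ through $\tilde\iota(k)$, using (4.2).

Together with (7.7), this gives
$$(H-i\partial_t)\Psi_a=e^{-it(E_*+\omega)}a\,\mathcal J\big[(\sigma\cdot D+V(\cdot,t\nabla\omega)-i\partial_t)\Phi\big]+O(t^{-7/4}\log^Ct).$$
The bracket, multiplied by $t$, is tame. By (7.2) and (7.6), the right side is $O(t^{-1}(\log t)^{-1-1/N})$, which is integrable at infinity. Hence
$$W_*a=\lim_{t\to\infty}e^{itH}\Psi_a(t)$$
exists, and $W_*$ extends to an isometry $L^2(\mathcal O)\to\mathcal H$.

Since $\|\mathcal J\partial_t\Phi\|\to0$, we have $e^{-isH}W_*=W_*e^{-is(E_*+\omega)}$. Since $\nabla\omega\ne0$ on $\mathcal O$, the range of $W_*$ is an infinite-dimensional invariant subspace of $\mathcal H_{ac}(H)$.

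Finally, let $M(t)$ be uniformly bounded and commute with the lattice translations. Then it commutes with $1_\delta=1(|k-K|<\delta)$. If $e^{itH}M(t)u\to u'$, then (7.6) gives
$$|\langle u',W_*a\rangle|=\lim_{t\to\infty}|\langle M(t)1_\delta u,\Psi_a(t)\rangle|\le C\|1_\delta u\|\,\|a\| .$$
The right side tends to $0$ as $\delta\to0$. Thus $u'\perp\operatorname{Ran}W_*$. ∎
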